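\documentclass{amsart}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[colorlinks]{hyperref}

\newcommand{\CC}{\mathbb{C}}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\FF}{\mathbb{F}}
\newcommand{\LL}{\mathbb{L}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\Aff}{\mathbb{A}}
\newcommand{\Gm}{\mathbb{G}_{\mathrm{m}}}
\newcommand{\Mc}{\mathcal{M}}
\newcommand{\Uc}{\mathcal{U}}
\newcommand{\Wc}{\mathcal{W}}
\newcommand{\Var}{\mathrm{Var}}
\newcommand{\Mot}{\mathrm{Mot}}
\newcommand{\Fil}{\mathrm{Fil}}
\newcommand{\Gr}{\mathrm{Gr}}
\newcommand{\CH}{\mathrm{CH}}
\newcommand{\Hom}{\mathrm{Hom}}
\newcommand{\Spec}{\operatorname{Spec}}
\newcommand{\cl}{\mathrm{cl}}
\newcommand{\lead}{\mathrm{lt}}

\theoremstyle{plain}
\newtheorem{maintheorem}{Theorem}
\renewcommand{\themaintheorem}{\Alph{maintheorem}}
\newtheorem{maincorollary}[maintheorem]{Corollary}
\newtheorem{theorem}{Theorem}[subsection]
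\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{question}[theorem]{Question}
\numberwithin{equation}{section}

\title[Motivic instability of hypersurfaces]{Motivic instability and zero-cycles: Hypersurfaces of fixed degree}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that, for every $d\geq 4$, the normalized classes of very general complex hypersurfaces of degree $d$ in $\PP^n$ have no limit as $n\to\infty$ in the Grothendieck ring of varieties completed by dimension. This answers a question of Sawin in the negative. The failure occurs in the leading term: for $n\geq 60$ the leading terms of these classes are linearly independent. In particular, such hypersurfaces are not $\LL$-equivalent to stably rational varieties. The proof attaches an integer-valued invariant of the localized Grothendieck ring to a degeneration, and applies it to explicit degenerations of hypersurfaces to affine quadric bundles over powers of an elliptic curve.
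\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

In this paper, we show that smooth hypersurfaces of fixed degree and growing dimension need not stabilize in the Grothendieck ring of varieties, although their cohomology does stabilize. The argument joins two subjects: motivic stabilization in the sense of Vakil--Wood \cite{VW}, and the specialization method for zero-cycles of Voisin \cite{Voi15}, Colliot-Th\'el\`ene--Pirutka \cite{CTP}, and Schreieder \cite{Sch}. The specialization method shows that a certain zero-cycle is non-zero. To separate classes in a Grothendieck ring one needs a quantity that can also be cancelled from both sides of an equation. We obtain one by proving that a natural space of linear functionals on cycles is finite dimensional.

\subsection{Stabilization in the dimension}
For a field $K$ of characteristic zero, let $\Mc_K=K_0(\Var/K)[\LL^{-1}]$, where $\LL=[\Aff^1]$. Let $\Fil_i\subset \Mc_K$ be the subgroup generated by the classes $[V]\LL^{-j}$ with $\dim V-j\leq i$. We write $\Mc=\Mc_\CC$ and $\widehat{\Mc}=\varprojlim_i \Mc/\Fil_{-i}$. The following question is recorded in \cite[\S 2.5]{GW}.

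\begin{question}[Sawin]\label{q:Sawin}
Fix $d$, and let $H_n\subset\PP^n$ be a sequence of smooth hypersurfaces of degree $d$. Does
\[ \lim_{n\to\infty}\frac{[H_n]-[\PP^{n-1}]}{\LL^{n-1}} \]
exist for the dimension filtration? Is the limit zero?
\end{question}

The usual realizations suggest that it is zero. For Hodge structures this follows from the Lefschetz hyperplane theorem, and for point counts over a sufficiently large finite field it follows from the Weil conjectures. As noted in \cite{GW}, a positive answer would have applications to a circle method in the Grothendieck ring, while a negative answer would show that the ring is richer than these realizations.

We call a collection of complex hypersurfaces \emph{very general} if they have defining equations whose coefficients, taken all together, are algebraically independent over $\QQ$. Such hypersurfaces are smooth.

\begin{maintheorem}\label{thm:A}
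Let $d\geq4$, and let $H_n\subset\PP^n_\CC$ be a very general sequence of hypersurfaces of degree $d$. Then no subsequence of
\[ \frac{[H_n]-[\PP^{n-1}]}{\LL^{n-1}} \]
converges in $\widehat{\Mc}$. The same holds in the completion of $\Mc\otimes\QQ$.
\end{maintheorem}

\begin{example}[\emph{Low degrees}]
For $d\leq2$, the difference $[H_n]-[\PP^{n-1}]$ is $0$ or $\LL^{(n-1)/2}$, so the limit is zero. Thus $d=3$ is the only degree in which Question \ref{q:Sawin} is not decided here. Our construction uses equations of degree four, and we prove nothing about cubics.
\end{example}

\subsection{Independence of leading terms}
Let $\Gr_0\Mc=\Fil_0/\Fil_{-1}$. The \emph{leading term} of an integral complex variety $V$ is
\[ \lead(V):=[V]\LL^{-\dim V}\in\Gr_0\Mc. \]
It is unchanged if $V$ is replaced by a dense open subset or by $V\times\Aff^1$. Hence it is a stable birational invariant, equal to $1$ for stably rational varieties.

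We call a pair $(d,n)$ \emph{admissible} if either $d\geq4$ and $n\geq60$, or $d\geq7$ and $n\geq3$. Theorem \ref{thm:A} is a consequence of the following more precise statement.

\begin{maintheorem}\label{thm:B}
Let $X_i\subset\PP^{n_i}_\CC$, $1\leq i\leq e$, be a very general collection of hypersurfaces of degrees $d_i$, with each $(d_i,n_i)$ admissible. Then
\[ 1,\ \lead(X_1),\ \ldots,\ \lead(X_e) \]
are linearly independent over $\ZZ$ in $\Gr_0\Mc$.
\end{maintheorem}

The pairs $(d_i,n_i)$ need not be distinct, and we have not tried to optimize the constant $60$.

Following \cite{KS}, two varieties are \emph{$\LL$-equivalent} if they have the same class in $\Mc$.

\begin{maincorollary}\label{cor:C}
Let $X\subset\PP^n_\CC$ be a very general hypersurface of degree $d$, with $(d,n)$ admissible. Then $X$ is not $\LL$-equivalent to any stably rational variety. Moreover,
\[ \LL^j\bigl([X]-1-\LL\,\xi\bigr)\neq0 \quad\text{in } K_0(\Var/\CC)\]
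for all $j\geq0$ and all $\xi\in K_0(\Var/\CC)$.
\end{maincorollary}

\begin{remark}\label{rmk:LL}
By Larsen--Lunts \cite{LL}, the case $j=0$ says exactly that $X$ is not stably rational. This case is known: it was proved in every positive dimension by Hotchkiss \cite{Hot} for $d\geq5$, and by B\"ohning, Graf von Bothmer, Pirutka, and Zhang \cite{BBPZ} for $d=4$. The Larsen--Lunts measure sends $\LL$ to zero, so it is not defined on $\Mc$. Since $\LL$ is a zero divisor \cite{Bor}, the statement for all $j$ is not a formal consequence of the statement for $j=0$. It is the statement for all $j$ that bears on Question~\ref{q:Sawin}.
\end{remark}

\subsection{An invariant of degenerations}
We write $H^m(-)$ for \'etale cohomology with coefficients in $\FF_2$. If $y$ is a scheme-theoretic point of a complex variety $Y$ and $\alpha\in H^m(Y)$, then $\alpha(y)\in H^m(\CC(y))$ denotes the restriction of $\alpha$ to the residue field.

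\begin{definition}\label{def:obs}
Let $K$ be the function field of a smooth connected complex curve, let $X/K$ be smooth, projective, and geometrically connected, and let $m\geq1$. An \emph{obstruction of degree $m$} for $X$ consists of:
\begin{enumerate}
\item the local ring $R\subset K$ of a closed point of the curve, and a smooth quasi-projective $R$-scheme $\Uc$ whose generic fiber is an open subscheme of $X$ and whose special fiber $U$ is non-empty and irreducible;
\item a smooth projective complex variety $Y$ containing $U$ as a dense open subset;
\item a class $\alpha\in H^m(Y)$ such that $\alpha(\eta)\neq0$ at the generic point $\eta$ of $Y$, and $\alpha(y)=0$ at every point $y\in Y\setminus U$.
\end{enumerate}
\end{definition}

We do not ask $\Uc$ to be proper, so only one piece of the degeneration has to be understood.

\begin{maintheorem}\label{thm:D}
If $X/K$ has an obstruction of degree $m$, then there is a group homomorphism $\rho:\Mc_K\to\ZZ$ such that:
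\begin{enumerate}
\item $\rho(\Fil_{-1})=0$;
\item $\rho([X]\LL^{-\dim X})>0$;
\item $\rho([Z_K]\LL^{-\dim Z})=0$ for every smooth connected projective complex variety $Z$ such that $\gamma(z)=0$ for all $\gamma\in H^m(Z)$ and all points $z\in Z$. In particular, $\rho(1)=0$.
\end{enumerate}
\end{maintheorem}

\begin{remark}
To prove stable irrationality it is enough to have an unramified class on $Y$. Unramified cohomology groups of complex varieties can be infinite, however. We require $\alpha$ to lie in $H^m(Y)$ itself, and this is what makes $\rho$ finite.
\end{remark}

\subsection{Related work}

\subsubsection{The specialization method}
After \cite{Voi15,CTP}, stable irrationality of very general hypersurfaces was proved in a linear range of degrees by Totaro \cite{Tot}, in a logarithmic range by Schreieder \cite{Sch}, and then in the ranges of Remark \ref{rmk:LL}. We take several ideas from this literature. The use of Pfister forms to control symbols on quadric bundles goes back to Colliot-Th\'el\`ene--Ojanguren \cite{CTO}. Asking a class to vanish on the boundary and pairing it with zero-cycles, as in Merkurjev \cite{Mer}, is Schreieder's form of the method. Working with an open piece of a degeneration follows Lange--Schreieder \cite{LS} and Lange--Zhang \cite{LZ}. Quadric bundles of unbounded rank with equations of bounded degree are used in \cite{Hot}.

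Our quadric bundles lie over abelian varieties, so that the class is global from the outset. Its non-vanishing is proved by a variant of an argument of Gabber \cite[Appendix]{CT}. We do not use the results of \cite{Hot,BBPZ}.

\subsubsection{Invariants that survive inverting $\LL$}
Ekedahl \cite{Eke} used torsion in integral cohomology to distinguish classes in the completed Grothendieck ring. A smooth hypersurface has no such torsion. Nicaise--Shinder \cite{NS} study degenerations in the Grothendieck ring through the motivic volume, which is a signed sum over all strata of a special fiber. Our invariant is instead the dimension of a vector space, so one stratum suffices for a lower bound.

One could also try to obstruct the equality $\lead(X)=1$ by ruling out a cohomological decomposition of the diagonal with finite coefficients. On cohomological decompositions, see Voisin \cite{Voi17} and Ottem \cite{Ott}. Our argument does not pass through them.

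\subsubsection{The motivic circle method}
Bilu--Browning \cite{BB} develop the circle method in the Grothendieck ring and estimate the error terms in a topology defined by Hodge-theoretic weights. Theorem \ref{thm:A} shows that the simplest estimate of this kind, the one comparing a hypersurface of low degree with a hyperplane, is false when weight is replaced by dimension.

\subsection{Outline}
Section \ref{sec:prelim} states the standard facts that we need. Section \ref{sec:invariant} constructs $\rho$ and proves Theorem \ref{thm:D}. Section \ref{sec:degen} produces obstructions for hypersurfaces. In Section \ref{sec:proofs} we deduce Theorems \ref{thm:A} and \ref{thm:B} and Corollary \ref{cor:C}.

\subsection{Notation}
Varieties are separated schemes of finite type over a field. Chow groups have integer coefficients. A ring or field written as a subscript denotes base change. If $L$ is a field of characteristic different from $2$ and $a_1,\ldots,a_m\in L^\times$, then $(a_1,\ldots,a_m)\in H^m(L)$ is the cup product of their Kummer classes.

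\section{Some motives and cohomology classes}\label{sec:prelim}
In this section we collect the inputs to the proof. None of them is new.

\subsection{Chow motives}\label{subsec:motives}
Let $K$ have characteristic zero, and let $\Mot_K$ be the additive category of Chow motives over $K$ with integer coefficients. For a smooth connected projective $K$-variety $W$ and $j\in\ZZ$, let $W(j)$ be the motive of $W$ tensored with the $(-j)$th power of the Lefschetz motive. Then
\[ \Hom(W(j),W'(j'))=\CH^{\dim W+j'-j}(W\times W'), \]
and every motive is a direct summand of a finite direct sum of motives $W(j)$. For any field extension $F/K$, the action of correspondences gives an additive functor $A_F$ from $\Mot_K$ to abelian groups with
\[ A_F(W(j))=\CH^j(W_F). \]

Let $K_0(\Mot_K)$ be the Grothendieck group for direct sums. By Gillet--Soul\'e \cite{GS} (see also \cite{Bit}), there is a homomorphism
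\begin{equation}\label{eqn:chi}
\chi:\Mc_K\to K_0(\Mot_K),\qquad \chi([W]\LL^{-j})=[W(j)]
\end{equation}
for all such $W$ and $j$. By resolution of singularities and induction on dimension, $\Fil_{-1}$ is generated by the classes $[W]\LL^{-j}$ with $W$ smooth, connected, and projective and $j>\dim W$.

\subsection{A pairing}
Let $V$ be a smooth connected projective complex variety of dimension $v$, let $\kappa/\CC$ be a field extension, and let $\pi:V_\kappa\to\Spec\kappa$ be the structure map. The cycle class and the Gysin map define a pairing
\[ \CH^j(V_\kappa)\times H^{m+2(v-j)}(V)\to H^m(\kappa),\qquad \langle z,\gamma\rangle=\pi_*(\cl(z)\cup\gamma_\kappa). \]

\begin{lemma}\label{lem:pairing}
Let $V$ and $Y$ be smooth connected projective complex varieties, and let $\alpha\in H^m(Y)$.
\begin{enumerate}
\item If $P$ is a closed point of $Y_\kappa$ with image $y\in Y$, and $\alpha(y)=0$, then $\langle P,\alpha\rangle=0$.
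\item For $\beta\in\CH_j(V\times Y)$ and $z\in\CH^j(V_\kappa)$, we have
\[ \langle\beta_*z,\alpha\rangle=\langle z,\beta^*\alpha\rangle, \]
where $\beta_*z\in\CH_0(Y_\kappa)$ and $\beta^*\alpha\in H^{m+2(\dim V-j)}(V)$ are given by the action of the correspondence $\beta$.
\end{enumerate}
\end{lemma}
\begin{proof}
By the projection formula, $\langle P,\alpha\rangle$ is the corestriction to $\kappa$ of the pullback of $\alpha$ to $\Spec\kappa(P)$. That pullback is the image of $\alpha(y)$, which proves (1). In (2), both sides equal the pushforward from $(V\times Y)_\kappa$ of the cup product of the pullbacks of $\cl(z)$, $\cl(\beta)$, and $\alpha$.
\end{proof}

\subsection{Symbols}\label{subsec:symbols}
We use four facts from Galois cohomology. For the first three see \cite{Ser,GMS}, and for the last see \cite{EL}.
\begin{enumerate}
\item[(S1)] If $L/\CC$ has transcendence degree less than $m$, then $H^m(L)=0$.
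\item[(S2)] Let $L$ have characteristic different from $2$. Restriction from $L$ to a purely transcendental extension is injective on $H^m$. The symbol $(x_1,\ldots,x_m)$ is non-zero over the rational function field $L(x_1,\ldots,x_m)$.
\item[(S3)] If $L$ is a complete discretely valued field whose residue field $L_0$ has characteristic different from $2$, then inflation $H^m(L_0)\to H^m(L)$ is injective. It sends a symbol to the symbol of any lifts of its entries.
\item[(S4)] Let $L\supset\CC$ and $a_1,\ldots,a_m\in L^\times$. If the Pfister form
\[ \sum_{I\subset\{1,\ldots,m\}}\Bigl(\prod_{i\in I}a_i\Bigr)z_I^2 \]
is isotropic over $L$, then $(a_1,\ldots,a_m)=0$.
\end{enumerate}

\section{Functionals on cycles}\label{sec:invariant}
In this section we prove Theorem \ref{thm:D}. An obstruction defines a functional on zero-cycles of $X$. Composing it with all correspondences into $X$ gives a space of functionals on the cycles of any other variety. We show that each of these is determined by finitely many cohomology classes on the special fiber of one fixed model.

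We fix $X$ and an obstruction $(R,\Uc,Y,\alpha)$ of degree $m$.

\subsection{The basic functional}
Let $S=\mathcal{O}_{\Uc,\eta}$, where $\eta$ is the generic point of $U$. Since $\Uc$ is smooth over $R$, the ring $S$ is a discrete valuation ring with the same uniformizer as $R$. Its fraction field and residue field are
\[ F=K(X)\qquad\text{and}\qquad\kappa=\CC(Y). \]

Write $R=\mathcal{O}_{C,0}$ for a smooth complex curve $C$, and let $i:\{0\}\to C$ be the inclusion. After shrinking $C$, we may spread $\Uc$ out to a smooth $C$-scheme. Then $\Spec S$ is the limit of the affine neighborhoods of $\eta$, which are smooth over $C$. Consequently, if $\mathcal{V}$ is a smooth complex variety over $C$, then $\mathcal{V}_S$ is a limit of smooth complex varieties along open immersions, and its Chow groups are the corresponding direct limits. All of the intersection theory below therefore reduces to intersection theory on complex varieties.

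The refined Gysin map $i^!$ is intersection with the special fiber. It kills cycles supported on that fiber, since the fiber is a principal divisor. So it induces the specialization map
\[ \mathrm{sp}:\CH_0(\Uc_F)\to\CH_0(U_\kappa), \]
computed by extending a class to $\Uc_S$ in any way and applying $i^!$ (cf. \cite[\S20.3]{Ful}).

By Lemma \ref{lem:pairing}(1), the map $\langle-,\alpha\rangle$ on $\CH_0(Y_\kappa)$ kills cycles supported on $(Y\setminus U)_\kappa$. By the localization sequence, it descends to $\CH_0(U_\kappa)$. We define $\phi$ to be the composite
\[ \CH_0(X_F)\longrightarrow\CH_0(\Uc_F)\xrightarrow{\ \mathrm{sp}\ }\CH_0(U_\kappa)\xrightarrow{\langle-,\alpha\rangle}H^m(\kappa). \]

\begin{lemma}\label{lem:nonzero}
The map $\phi$ is non-zero.
\end{lemma}
\begin{proof}
The generic point of $X$ defines a point $\delta\in X(F)$. It extends to the section of $\Uc_S$ given by the natural map $\Spec S\to\Uc$, and the reduction of this section is the $\kappa$-point of $U$ defined by $\eta$. Thus $\phi(\delta)=\alpha(\eta)\neq0$.
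\end{proof}

\subsection{A finiteness statement}
Let $M=X(\dim X)$, so that $A_F(M)=\CH_0(X_F)$. For $N\in\Mot_K$, put
\[ \Phi(N):=\{\phi\circ A_F(b)\;:\;b\in\Hom(N,M)\}\subset\Hom(A_F(N),H^m(\kappa)). \]
This is an $\FF_2$-vector space, contravariant in $N$. Since $A_F$ is additive,
\begin{equation}\label{eqn:additive}
\Phi(N\oplus N')\cong\Phi(N)\oplus\Phi(N').
\end{equation}

\begin{proposition}\label{prop:finite}
The space $\Phi(N)$ is finite for every $N\in\Mot_K$. If $Z$ is as in Theorem \ref{thm:D}(3), then $\Phi(Z_K(\dim Z))=0$.
\end{proposition}
\begin{proof}
By (\ref{eqn:additive}), it suffices for the first claim to treat $N=W(j)$. Let $w=\dim W$. After shrinking $C$, resolution of singularities gives a smooth complex variety $\Wc$, flat and projective over $C$ with generic fiber $W$, such that the reduced irreducible components $W_1,\ldots,W_l$ of the special fiber $\Wc_0$ are smooth. Write $\iota_a:W_a\to\Wc_0$ for the inclusions. We fix this model.

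For each $z\in\CH^j(W_F)$, choose once and for all an extension $\bar z\in\CH^j(\Wc_S)$. Let $z_a\in\CH^j(W_{a,\kappa})$ be its pullback to the $a$th component.

Now let $b\in\Hom(W(j),M)=\CH_j(W\times X)$. Restrict $b$ to $W\times\Uc_K$ and extend it to a class $\bar b$ on $\Wc\times_C\Uc$. Then $i^!\bar b\in\CH_j(\Wc_0\times U)$. Every integral subvariety of $\Wc_0\times U$ lies in some $W_a\times U$. Taking closures, we find $\beta_a\in\CH_j(W_a\times Y)$ with
\[ i^!\bar b=\sum_a(\iota_a\times\mathrm{id})_*\bigl(\beta_a|_{W_a\times U}\bigr). \]
The classes $\beta_a$ are defined over $\CC$ and do not depend on $z$.

Let $p$ and $q$ be the projections from $\Wc_S\times_S\Uc_S$ to $\Wc_S$ and $\Uc_S$. The map $q$ is proper, and we write $q_0$ for its special fiber. The class $q_*(p^*\bar z\cap\bar b_S)$ extends $(b_*z)|_{\Uc_F}$. A Chow class on a smooth variety acts on the Chow groups of all schemes over that variety, and this action commutes with proper pushforward and refined Gysin maps \cite[\S8.1, \S\S17.1--17.4]{Ful}. Moreover, $i^!$ commutes with proper pushforward and flat pullback \cite[Theorem 6.2]{Ful}. Therefore
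\begin{align*}
\mathrm{sp}\bigl((b_*z)|_{\Uc_F}\bigr)
&=i^!q_*(p^*\bar z\cap\bar b_S)\\
&=q_{0*}\bigl(p^*\bar z\cap(i^!\bar b)_\kappa\bigr)
=\sum_a(\beta_{a*}z_a)|_{U_\kappa}.
\end{align*}
Pairing with $\alpha$ and applying Lemma \ref{lem:pairing}(2), we obtain
\begin{equation}\label{eqn:key}
\phi(b_*z)=\sum_{a=1}^l\langle z_a,\beta_a^*\alpha\rangle.
\end{equation}
The $z_a$ were chosen independently of $b$. Hence the functional $\phi\circ A_F(b)$ is determined by the element
\[ (\beta_a^*\alpha)_a\in\bigoplus_{a=1}^lH^{m+2(w-j)}(W_a). \]
This group is finite, which proves the first claim.

For the second claim, take $W=Z_K$, $j=\dim Z$, and $\Wc=Z\times C$. The right side of (\ref{eqn:key}) is then the pairing of a zero-cycle on $Z_\kappa$ with a class in $H^m(Z)$. It vanishes by Lemma \ref{lem:pairing}(1) and the hypothesis on $Z$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:D}]
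By (\ref{eqn:additive}) and Proposition \ref{prop:finite}, the function $N\mapsto\dim_{\FF_2}\Phi(N)$ defines a homomorphism $K_0(\Mot_K)\to\ZZ$. Let $\rho$ be its composite with (\ref{eqn:chi}).

If $j>\dim W$, then $\CH^j(W_F)=0$, so $\Phi(W(j))=0$. This proves (1). Taking $b$ to be the identity shows that $\phi\in\Phi(M)$, so (2) follows from Lemma \ref{lem:nonzero}. Part (3) is the second claim of Proposition \ref{prop:finite}.
\end{proof}

\section{Degenerations of hypersurfaces}\label{sec:degen}
In this section we construct obstructions for hypersurfaces in the admissible range. Near a subvariety cut out by equations $g_1,\ldots,g_r$, our hypersurfaces will look like $\sum c_jg_j^2=c_1$ after rescaling the $g_j$. If the scales are sufficiently far apart, the term $c_jg_j^2$ only matters modulo $g_1,\ldots,g_{j-1}$. This freedom lets us lower the degree to four.

\subsection{A class on a power of an elliptic curve}
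Let $E$ be the elliptic curve over $\QQ$ with affine equation
\[ u^2=x\bigl(x^2+\tfrac13x+1\bigr), \]
and let $E^\circ$ be the open subset of the affine curve where $xu\neq0$. We regard both as complex curves unless another field is indicated. The divisor of $x$ is $2(0,0)-2\infty$. Thus $\sqrt{x}$ defines an \'etale double cover of $E$, with a class $\epsilon\in H^1(E)$. Put
\[ \epsilon_m=\mathrm{pr}_1^*\epsilon\cup\cdots\cup\mathrm{pr}_m^*\epsilon\in H^m(E^m). \]
Its restriction to the generic point is $(x_1,\ldots,x_m)$, where $x_i=x\circ\mathrm{pr}_i$.

\begin{lemma}\label{lem:Gabber}
The symbol $(x_1,\ldots,x_m)$ is non-zero in $H^m(\CC(E^m))$.
\end{lemma}
\begin{proof}
Suppose that it vanishes. Then it vanishes over $k(E^m)$ for some finitely generated field $k\subset\CC$, and we may assume $\sqrt3\in k$. Choose a discrete valuation on $k$ that is positive on $3$, and let $k_0$ be its residue field. Let $L$ be the completion of $k(x_1,\ldots,x_m)$ for the Gauss extension of this valuation. The residue field of $L$ is $k_0(x_1,\ldots,x_m)$, of characteristic $3$. By Hensel's lemma,
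\[ x_i\bigl(x_i^2+\tfrac13x_i+1\bigr)=\frac{x_i^2}{3}\bigl(1+3x_i+3x_i^{-1}\bigr) \]
is a square in $L$. So $k(E^m)$ embeds in $L$ over $k(x_1,\ldots,x_m)$, and the symbol vanishes over $L$. This contradicts (S2) and (S3).
\end{proof}

\subsection{Chains of squares}
Let $T=\Gm^n\subset\Aff^n\subset\PP^n$, and let $\Lambda$ be the ring of Laurent polynomials over $\QQ$ in the coordinates of $\Aff^n$.

\begin{definition}\label{def:chain}
A \emph{chain} of type $(d,n,m)$, where $m\geq1$ and $r:=n-m\geq2$, consists of $2m$ distinct coordinates $x_1,u_1,\ldots,x_m,u_m$ and an ordered list of triples $(g_j,f_j,c_j)\in\Lambda^3$, $1\leq j\leq r$, with the following properties.
\begin{enumerate}
\item The chosen coordinates define an isomorphism of schemes from
\[ B:=\{g_1=\cdots=g_r=0\}\subset T_\CC \]
to $(E^\circ)^m$.
\item Each $f_j$ is a polynomial of degree at most $d$, and
\[ f_j\equiv c_jg_j^2\pmod{(g_1,\ldots,g_{j-1})\Lambda}. \]
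\item The $c_j$ are Laurent monomials in $x_1,\ldots,x_m$ whose exponent vectors are pairwise distinct modulo $2$. Moreover, $c_1$ is a polynomial of degree at most~$d$.
\end{enumerate}
\end{definition}

\begin{example}[\emph{Degree seven}]\label{ex:seven}
Let $n\geq3$ and $m=\lfloor n/2\rfloor$. For $1\leq j\leq m$, take
\[ g_j=u_j^2-x_j\bigl(x_j^2+\tfrac13x_j+1\bigr),\qquad f_j=x_jg_j^2,\qquad c_j=x_j. \]
If $n$ is odd, call the remaining coordinate $p$ and append the triple $(p,p^2,1)$. This is a chain of type $(d,n,m)$ for every $d\geq7$.
\end{example}

Given a chain, put $\nu_j=3^{r-j}$. For a complex polynomial $G$ of degree at most $d$ on $\Aff^n$, define a polynomial over $\CC(t)$ by
\begin{equation}\label{eqn:family}
P_G=\sum_{j=1}^rt^{-2\nu_j}f_j-c_1+tG.
\end{equation}

\begin{proposition}\label{prop:obstruction}
Let $X\subset\PP^n_{\CC(t)}$ be defined by the degree $d$ homogenization of $P_G$, and suppose that $X$ is smooth. Then $X_K$ has an obstruction of degree $m$ for every finite extension $K/\CC(t)$.
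\end{proposition}
\begin{proof}
It suffices to treat $K=\CC(t)$ and $R=\CC[t]_{(t)}$. Indeed, base change to the local ring of a point above $t=0$ preserves smoothness and does not change the special fiber.

We first construct $\Uc$. Write $f_j=c_jg_j^2+\sum_{i<j}h_{ij}g_i$ with $h_{ij}\in\Lambda$. Let $\Uc\subset(T\times\Aff^r)_R$ be defined by the equations
\begin{gather}
g_j=t^{\nu_j}z_j\qquad(1\leq j\leq r),\label{eqn:rescale}\\
\sum_jc_jz_j^2-c_1+\sum_{i<j}t^{\nu_i-2\nu_j}h_{ij}z_i+tG=0.\label{eqn:quadric}
\end{gather}
All of the displayed exponents of $t$ are positive, since $\nu_i\geq3\nu_j$ for $i<j$. Over $K$, the equations (\ref{eqn:rescale}) eliminate the $z_j$, and (\ref{eqn:quadric}) becomes $P_G=0$. Thus $\Uc_K=X\cap T_K$. The special fiber is
\[ U=\Bigl\{\sum_jc_jz_j^2=c_1\Bigr\}\subset B\times\Aff^r. \]

We check smoothness along $U$. The scheme $B$ is smooth of codimension $r$ in $T$, so $dg_1,\ldots,dg_r$ are independent along it. At $t=0$, the equations (\ref{eqn:rescale}) have zero derivatives in the $z_j$. The derivatives of (\ref{eqn:quadric}) in the $z_j$ are $2c_jz_j$, and these do not all vanish on $U$ because the $c_j$ are units. The relative Jacobian therefore has rank $r+1$ along $U$. As $X$ is smooth, $\Uc$ is smooth over $R$.

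Next we construct $Y$ and $\alpha$. Identify $B$ with an open subset of $E^m$, and let
\[ \overline U=\Bigl\{\sum_{j=1}^rc_jz_j^2=c_1z_0^2\Bigr\}\subset B\times\PP^r. \]
The fibers of $\overline U\to B$ are smooth quadrics of dimension $r-1\geq1$. So $\overline U$ is smooth and irreducible, and it contains $U$ as a dense open subset. Let $Y$ be a projective resolution of the closure of $\overline U$ in $E^m\times\PP^r$ that is an isomorphism over $\overline U$. The projection $\pi:Y\to E^m$ satisfies $\pi^{-1}(B)=\overline U$. Set $\alpha=\pi^*\epsilon_m$.

The generic fiber of $\pi$ is a smooth quadric with the rational point $(1:1:0:\cdots:0)$. Hence $\CC(Y)$ is purely transcendental over $\CC(E^m)$, and $\alpha(\eta)\neq0$ by Lemma \ref{lem:Gabber} and (S2).

Finally, let $y\in Y\setminus U$. If $\pi(y)$ is not the generic point of $E^m$, then $\epsilon_m(\pi(y))=0$ by (S1), so $\alpha(y)=0$. If $\pi(y)$ is the generic point, then $y$ lies in $\overline U\cap\{z_0=0\}$. The form $\sum c_jz_j^2$ is then isotropic over $\CC(y)$. By Definition \ref{def:chain}(3), it is isometric to a subform of the Pfister form of $x_1,\ldots,x_m$. Thus $\alpha(y)=(x_1,\ldots,x_m)=0$ by (S4).
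\end{proof}

\subsection{Chains of quartics}
To reach degree four, we introduce coordinates that stand for products of other coordinates. Each $f_j$, apart from a few padding terms, will be a product of two quadrics that both become monomial multiples of $g_j$ modulo the earlier equations. The monomials must be arranged so that no square class is used twice.

\begin{proposition}\label{prop:quartic}
For every $n\geq60$ there is an $m$ and a chain of type $(4,n,m)$. It is also a chain of type $(d,n,m)$ for every $d\geq4$.
\end{proposition}
\begin{proof}
Write $n=7k+4+h$ with $k\geq8$ and $0\leq h\leq6$. Name the coordinates
\[ x_i,u_i,a_i,b_i,e_i,v_i,w_i\quad(1\leq i\leq k),\qquad s,u,e,v,\qquad p_1,\ldots,p_h. \]
Indices in the first group are read modulo $k$. We take $m=k+1$, with distinguished pairs $(x_1,u_1),\ldots,(x_k,u_k)$ and $(s,u)$. Define the polynomials of degree one
\[ \ell_i=e_i+\tfrac13x_i+1,\qquad \ell=e+\tfrac13s+1. \]

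The triples are listed below. They are ordered by row, and within a row by increasing $i$. In rows 2 and 4 the range is $2\leq i\leq k$; in rows 5--8 it is $1\leq i\leq k$; and in row 12 it is $1\leq i\leq h$.
\[
\renewcommand{\arraystretch}{1.3}
\begin{array}{r|l|l|l}
 & g & f & c\\ \hline
1 & a_1-sx_1 & (a_1-sx_1)^2 & 1\cdot1\\
2 & a_i-sx_i & (a_i-sx_i)(x_{i-1}a_i-a_{i-1}x_i) & 1\cdot x_{i-1}\\
3 & b_1-x_1x_2 & (b_1-x_1x_2)(sb_1-a_1x_2) & 1\cdot s\\
4 & b_i-x_ix_{i+1} & (sb_i-a_ix_{i+1})(x_{i-1}b_i-b_{i-1}x_{i+1}) & s\cdot x_{i-1}\\
5 & e_i-x_i^2 & (x_{i-1}e_i-b_{i-1}x_i)(x_{i+1}e_i-b_ix_i) & x_{i-1}\cdot x_{i+1}\\
6 & x_iv_i-x_{i+1}u_i & (e_iv_i-b_iu_i)(b_iv_i-e_{i+1}u_i) & x_i\cdot x_{i+1}\\
7 & w_i-sv_i & (x_iw_i-a_iv_i)(x_{i+3}w_i-a_{i+3}v_i) & x_i\cdot x_{i+3}\\
8 & x_i\ell_i-u_i^2 & (x_i\ell_i-u_i^2)(a_{i+1}\ell_i-w_iu_i) & 1\cdot(sx_{i+1}/x_i)\\
9 & e-s^2 & (x_1e-a_1s)(x_5e-a_5s) & x_1\cdot x_5\\
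10 & v-x_ku & (sv-a_ku)(x_kv-e_ku) & s\cdot x_k\\
11 & s\ell-u^2 & (s\ell-u^2)(a_k\ell-vu) & 1\cdot x_k\\
12 & p_i & b_1x_{i+2}\,p_i^2 & x_1x_2x_{i+2}
\end{array}
\]
There are $6k+3+h=n-m$ triples. We verify the three conditions of Definition~\ref{def:chain}.

On the torus, the equations $g=0$ outside rows 8 and 11 successively eliminate the undistinguished coordinates:
\begin{equation}\label{eqn:substitutions}
\begin{gathered}
a_i=sx_i,\qquad b_i=x_ix_{i+1},\qquad e_i=x_i^2,\qquad v_i=\frac{x_{i+1}u_i}{x_i},\\
w_i=\frac{sx_{i+1}u_i}{x_i},\qquad e=s^2,\qquad v=x_ku,\qquad p_i=0.
\end{gathered}
\end{equation}
Rows 8 and 11 then become the equation of $E$ in the pairs $(x_i,u_i)$ and $(s,u)$. This proves (1).

Every $f$ is a polynomial of degree at most four. In rows 1--11, the entry $c$ is written as a product of two monomials $\mu\cdot\mu'$. The substitutions (\ref{eqn:substitutions}) coming from strictly earlier triples turn the two factors of $f$ into $\mu g$ and $\mu'g$. For instance, in rows 6 and 8,
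\begin{align*}
e_iv_i-b_iu_i&\equiv x_i(x_iv_i-x_{i+1}u_i),\\
b_iv_i-e_{i+1}u_i&\equiv x_{i+1}(x_iv_i-x_{i+1}u_i),\\
a_{i+1}\ell_i-w_iu_i&\equiv(sx_{i+1}/x_i)(x_i\ell_i-u_i^2).
\end{align*}
Rows 2 and 4 are the only ones that use a substitution from their own row, and they use the one with index $i-1$. Row 12 uses only $b_1=x_1x_2$. This proves (2).

Modulo squares, the monomials $c$ are as follows.
\begin{itemize}
\item Rows 1, 2, and 11 give $1,x_1,\ldots,x_k$.
\item Rows 3, 4, and 10 give $s,sx_1,\ldots,sx_k$.
\item Rows 6, 5, 7, and 9 give products $x_ix_j$ with $i$ and $j$ at cyclic distance $1$, $2$, $3$, and $4$ respectively. As $k\geq8$, no unordered pair is repeated.
\item Row 8 gives the products $sx_ix_{i+1}$.
\item Row 12 gives the products $x_1x_2x_j$ with $3\leq j\leq h+2\leq k$.
\end{itemize}
These are pairwise distinct, and $c_1=1$. This proves (3).
\end{proof}

\section{Instability results}\label{sec:proofs}
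In this section we combine Theorem \ref{thm:D} with the degenerations of Section \ref{sec:degen}. We prove Theorem \ref{thm:B} first and then deduce the remaining statements of the introduction.

\subsection{Linear independence}
Recall that the virtual Poincar\'e polynomial defines a ring homomorphism $\Mc\to\ZZ[q^{\pm1}]$. It sends $\LL$ to $q^2$, and it sends a non-empty variety $V$ to a polynomial of degree $2\dim V$.

\begin{proof}[Proof of Theorem \ref{thm:B}]
Suppose that
\begin{equation}\label{eqn:relation}
a_0+\sum_{i=1}^ea_i[X_i]\LL^{1-n_i}\in\Fil_{-1}
\end{equation}
with $a_i\in\ZZ$. If $a_i=0$ for all $i\geq1$, then the virtual Poincar\'e polynomial gives $a_0=0$. Otherwise, discard the $X_i$ with $a_i=0$ and renumber so that $n_1\leq n_i$ for all $i$. We derive a contradiction.

By Example \ref{ex:seven} or Proposition \ref{prop:quartic}, there is a chain of type $(d_1,n_1,m)$ for some $m$, and $1\leq m\leq n_1-2$. Let $G$ be the dehomogenized equation of $X_1$. Let $X/\CC(t)$ be the hypersurface of degree $d_1$ defined by the polynomial $P_G$ of (\ref{eqn:family}).

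The coefficients of $P_G-tG$ lie in $\QQ(t)$. Hence the coefficients of $P_G$, together with those of the $X_i$ for $i\geq2$, are algebraically independent over $\QQ(t)$, and so over $\QQ$. Let $\Omega$ be an algebraic closure of $\CC(t)$. The algebraically closed fields $\CC$ and $\Omega$ have the same infinite transcendence degree over $\QQ$. There is therefore an isomorphism $\sigma:\CC\to\Omega$ that sends each coefficient of $G$ to the corresponding coefficient of $P_G$ and fixes the coefficients of the other hypersurfaces.

Base change along $\sigma$ takes $X_1$ to $X_\Omega$, so $X$ is smooth. For $i\geq2$, it takes $X_i$ to the constant hypersurface $X_{i,\Omega}$. We transport (\ref{eqn:relation}) to $\Mc_\Omega$ along $\sigma$. The resulting relation involves only finitely many varieties, isomorphisms, and cut-and-paste identities, so it descends to a finite extension $K/\CC(t)$:
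\begin{equation}\label{eqn:relationK}
a_0+a_1[X_K]\LL^{1-n_1}+\sum_{i\geq2}a_i[X_{i,K}]\LL^{1-n_i}\in\Fil_{-1}\subset\Mc_K.
\end{equation}
By Proposition \ref{prop:obstruction}, $X_K$ has an obstruction of degree $m$. Let $\rho:\Mc_K\to\ZZ$ be given by Theorem \ref{thm:D}.

For $i\geq2$, we have $m<n_i-1=\dim X_i$. By the Lefschetz hyperplane theorem, every class in $H^m(X_i)$ is restricted from $\PP^{n_i}$. Every point of $\PP^{n_i}$ lies in a standard affine chart, and $H^m(\Aff^{n_i})=0$. Thus every class in $H^m(X_i)$ vanishes at every point of $X_i$, and Theorem \ref{thm:D}(3) applies. Applying $\rho$ to (\ref{eqn:relationK}) now gives
\[ a_1\,\rho\bigl([X_K]\LL^{1-n_1}\bigr)=0. \]
This contradicts $a_1\neq0$ and Theorem \ref{thm:D}(2).
\end{proof}

\subsection{Divergence and $\LL$-equivalence}

\begin{proof}[Proof of Theorem \ref{thm:A}]
Let $s_n=([H_n]-[\PP^{n-1}])\LL^{1-n}$. Then $s_n\in\Fil_0$, and its image in $\Gr_0\Mc$ is $\lead(H_n)-1$. By Theorem \ref{thm:B}, the images of the $s_n$ for $n\geq60$ are pairwise distinct in $(\Mc/\Fil_{-1})\otimes\QQ$. A subsequence converging in either completion would be eventually constant in this quotient.
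\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:C}]
By Theorem \ref{thm:B}, $\lead(X)\neq1$. Suppose that $[X]=[V]$ in $\Mc$ with $V$ stably rational. The virtual Poincar\'e polynomial gives $\dim X=\dim V$. Hence $\lead(X)=\lead(V)=1$, a contradiction.

For the second claim, we use Bittner's duality \cite{Bit}. This is a ring involution $\mathbb{D}$ of $\Mc$ with $\mathbb{D}(\LL)=\LL^{-1}$ and $\mathbb{D}([W])=[W]\LL^{-\dim W}$ for $W$ smooth, connected, and projective. Such classes $[W]$ generate $K_0(\Var/\CC)$, so $\mathbb{D}(\xi)\in\Fil_0$ for every $\xi\in K_0(\Var/\CC)$. If $\LL^j([X]-1-\LL\xi)=0$, then $[X]=1+\LL\xi$ in $\Mc$. Applying $\mathbb{D}$ gives
\[ [X]\LL^{-\dim X}-1=\LL^{-1}\mathbb{D}(\xi)\in\Fil_{-1}, \]
which again contradicts $\lead(X)\neq1$.
\end{proof}

\end{document}
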